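\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Undecidability of the generation problem over a fixed free subgroup of $\mathrm{SL}_3(\mathbb Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\rs}{\rightsquigarrow}

\begin{document}

\begin{abstract}
The generation problem for a group $G$ asks whether finitely many given elements generate $G$. We prove that it is undecidable for $\SL_3(\Z)$ even when all the elements but one are fixed. There are a finitely generated free subgroup $\Phi$ and a computable sequence of matrices $g_m$ such that $\langle\Phi,g_m\rangle$ is either $\SL_3(\Z)$ or the free product $\Phi*\Z$, and no algorithm decides which. Membership of a fixed matrix, finiteness of the index, freeness and torsion-freeness are therefore undecidable for the groups $\langle\Phi,g\rangle$. The proof simulates a reversible counter machine whose halting creates a copy of the Heisenberg group.
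\end{abstract}

\maketitle

\section{Introduction}

We study membership and generation problems for $3\times3$ integer matrices. The basic algorithmic problems for subgroups of the virtually free group $\SL_2(\Z)$ are decidable. By Mihailova's theorem \cite{Mih}, subgroup membership is undecidable in a direct product of two free groups, and hence in $\SL_4(\Z)$. The surveys \cite{DF,Dong} list dimension three as open. The usual constructions do not apply there, since $\SL_3(\Z)$ does not even contain a direct product of two noncommutative free monoids \cite{Ko}.

This led to the study of the Heisenberg group $\mathbb H\le\SL_3(\Z)$ of upper unitriangular matrices. Its identity problem was solved in \cite{Ko} and its semigroup membership problem in \cite{Col}. Roman'kov \cite{Rom} showed that a large direct power of $\mathbb H$ contains a fixed finitely generated submonoid $M$ for which the question ``$g\in M$?'' is undecidable. Further positive results for nilpotent groups are due to Bodart \cite{Bod} and Shafrir \cite{Sha}. Recently Dong and Rauzy \cite{DR} proved that torsion-freeness is undecidable for subgroups of $\SL_4(\Z)$, and Yang and Zhang \cite{YZ} proved that freeness is undecidable in $\SL_{12}(\Z)$.

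We return from $\mathbb H$ to $\SL_3(\Z)$ and keep the form of Roman'kov's theorem, in which only one element varies. We construct a fixed free subgroup $\Phi$ such that no algorithm separates the matrices $g$ with $\langle\Phi,g\rangle=\SL_3(\Z)$ from those with $\langle\Phi,g\rangle=\Phi*\Z$. The varying element is a generator. We do not obtain a single subgroup with undecidable membership problem.

The proof has two parts. First we store a number $m$ in a vector whose coordinates are Laurent polynomials in $\lambda^{m/2}$, where $\lambda$ is a quadratic unit. Polynomial identities allow a free matrix group to multiply and divide $m$ by $3$, $5$ and $7$, and so to run a counter machine. Then we combine this group with a conjugate of its transpose. If the machine halts, two transvections, one from each group, generate a Heisenberg group, and this forces finite index. Otherwise the two groups play ping-pong.

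Several ingredients are borrowed. Prime exponents as counters go back to Minsky \cite{Min}, and the reversible machines are Morita's \cite{Mor}. The passage from unipotent subgroups to finite index is due to Tits \cite{Tits} and Venkataramana \cite{Ven}. Ping-pong elements in prescribed congruence classes are used as in \cite{AGS,GM}.

\section{Counter machines and chains of curves}

\subsection{Reversible counter machines}
A counter machine has finitely many states and finitely many counters with nonnegative integer values. An instruction leads from one state to another. It does nothing, increments a counter, decrements a counter, or tests a counter for ``$=0$'' or ``$>0$''. A test can be executed only when it is true. The machine is \emph{deterministic} (\emph{reversible}) if any two instructions leaving (entering) the same state are opposite tests of one counter. By \cite{Mor}, there is a deterministic reversible two-counter machine, with an initial state $\sigma_0$ and a final state, for which the set of initial counter values leading to the final state is undecidable.

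We modify this machine, preserving these properties. Delete the instructions leaving the final state. Precede every decrement by a test ``$>0$'', using a new state. Finally add a third counter, initially zero. Redirect the instructions entering $\sigma_0$ to a new state, from which the machine increments the third counter and then enters $\sigma_0$ by the test ``$>0$'' of that counter. A new initial state leads to $\sigma_0$ by the opposite test. No instruction enters the new initial state.

The counters are encoded by the odd number $3^{c_1}5^{c_2}7^{c_3}$. An instruction on a counter now multiplies by, divides by, or tests divisibility by a prime $\ell\in\{3,5,7\}$. An input $m=3^{c_1}5^{c_2}$ is \emph{accepted} if the machine reaches the final state.

\subsection{Curves and moves}
Let $K=\Q(\sqrt2)\subset\R$ and $\mathcal O=\Z[\sqrt2]$. A bar denotes conjugation in $K$. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$ and $\xi_1,\xi_2,\xi_3$ the coordinate forms. A vector $x$ is \emph{regular} if $\xi_1x\ne0$ and $\xi_3x\ne0$.

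For $x\in K^3$ and a linear form $h$ on $K^3$ put
$$x^*=(\overline{\xi_3x},\overline{\xi_2x},\overline{\xi_1x}),\qquad h^*(x)=\overline{h(x^*)}.$$
Then $V=\{x:x^*=x\}$ is a $\Q$-form of $\R^3$. A matrix is called \emph{rational} if it preserves $V$. Equivalently, its rows are $(h,\zeta,h^*)$ with $\zeta^*=\zeta$. Let $\Omega$ be the matrix exchanging the first and third coordinates, and let
$$D=D(T)=\operatorname{diag}(T,1,T^{-1}).$$

A \emph{curve of degree $d$} is an expression
$$x(T)=\sum_{j=0}^dx_jT^{d/2-j},\qquad x_j\in K^3,\quad x_j^*=x_{d-j},\quad x_0\ne0.$$
A \emph{move} is a pair of curves $(x,y)$ with $y=Dx$. It is \emph{raising}, \emph{level} or \emph{lowering} according as $\deg y-\deg x$ is $2$, $0$ or $-2$. It is raising exactly when $\xi_1x_0\ne0$. For a level move
\begin{equation}\label{eq:level}
y_0=(\xi_1x_1,\xi_2x_0,0),\qquad \xi_3y_1=\xi_3x_0 .
\end{equation}
A level move is \emph{proper} if $\xi_1x_1$, $\xi_2x_0$ and $\xi_3x_0$ are nonzero.

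A \emph{chain} is a finite sequence of moves together with invertible rational matrices, the \emph{junctions}, each taking the output of a move to the input of the next. The \emph{reverse chain} consists of the moves $(\Omega y,\Omega x)$ and junctions $\Omega g^{-1}\Omega$ in the opposite order. Reversal exchanges raising and lowering and preserves properness.

\subsection{Admissible chains}
A junction $g$ is \emph{ordinary} if $g$ and $g^{-1}$ have no zero entries. A junction $B$ is \emph{special} if
$$B_{11}=B_{33}=0,\qquad B_{12}B_{21}>0,\qquad B_{23}B_{32}>0,$$
and all entries of $B^{-1}$ are positive. This implies $B_{13}B_{31}\ne0$. An example is
\begin{equation}\label{eq:B}
B=\begin{pmatrix}0&-1&1\\-1&3&-1\\1&-1&0\end{pmatrix},\qquad
B^{-1}=\begin{pmatrix}1&1&2\\1&1&1\\2&1&1\end{pmatrix}.
\end{equation}
For a special $B$ we have $DBD=TP_++P_0+T^{-1}P_-$ with constant matrices $P_0,P_\pm$, where
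$$P_+x=(B_{12}\xi_2x,B_{21}\xi_1x,0),\qquad P_-x=(0,B_{23}\xi_3x,B_{32}\xi_2x).$$

Consider a raising move with input $x$, and let $\kappa$ be the least $j>0$ with $x_j\ne0$. Suppose it is followed by a special junction $B$ and a proper level move. We call these two moves a \emph{pair}. Suppose the pair is followed by $\kappa+1$ proper level moves, reached through ordinary junctions $g_j=(h_j,\zeta_j,h_j^*)$. Let $y^j$ be the curve to which $g_j$ is applied, so that $y^1=DBDx$. Put
$$w_1=P_+x_\kappa,\qquad w_{j+1}=h_j(w_j)e_1.$$
These $\kappa+3$ moves form a \emph{guard} if the following conditions hold.
\begin{itemize}
\item[(G1)] The vector $x_0$ has no zero coordinate, and $P_+x_0$, $P_+x_\kappa$ are linearly independent.
\item[(G2)] The vector $g_1P_-x_0$ is regular.
\item[(G3)] Let $j\le\kappa$, and let $\eta$ be one of the four numbers $h_j(\pm w_j)$, $h_j(y_1^j\pm w_j)$. Then $\eta\ne0$, and the images of $(\eta,\zeta_j(y_0^j),0)$ under $g_{j+1}$ and $g_j^{-1}$ are regular.
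\end{itemize}
If a junction $g$ precedes the raising move, we also require:
\begin{itemize}
\item[(G4)] The six vectors $g_1P_\pm ge_i$ are regular.
\end{itemize}
Since $g_1$ has no zero entries, (G4) says that the columns of $g$ avoid finitely many planes.

A chain is \emph{admissible} if its level moves are proper, every raising move of the chain and of its reverse begins a guard, these guards are disjoint, and all junctions outside pairs are ordinary. Level moves outside pairs are called \emph{plain}.

\section{Auxiliary assertions}

``Generic'' will mean outside a proper Zariski closed subset of the $\Q$-vector space under consideration. Generic points are dense in the real topology. To check that a condition is generic we may extend scalars to $\R$, where the rows $h,\zeta,h^*$ become independent real forms.

A curve $x$ of degree $d$ is \emph{nondegenerate} if $x_0$ is linearly independent of each of the vectors $x_1,x_d,e_1,e_2,e_3$. By \eqref{eq:level}, the output of a proper level move is nondegenerate.

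\begin{lemma}\label{le:generic}
Let $x$ be nondegenerate, and let $g=(h,\zeta,h^*)$ be generic subject to $h(x_0)=0$. Then $g$ is ordinary and $(gx,Dgx)$ is a proper level move. We may also require that $h$ and $h^*$ do not vanish at finitely many given vectors outside $\R x_0$ and $\R x_d$ respectively, and that the columns of $g^{-1}$ avoid finitely many given planes.
\end{lemma}
Proof. In the real projective plane the kernels of $h$, $h^*$ and $\zeta$ are a generic line through $x_0$, a generic line through the different point $x_d$, and a generic line. The columns of $g^{-1}$ are the vertices of this triangle, and each of them is a generic point. All the assertions follow. \hfill$\square$

\begin{lemma}\label{le:guard}
Let $x_0$ be independent of $x_\kappa$ and of $x_d$. For generic rational $g$, the move $(gx,Dgx)$ begins a guard satisfying \textup{(G1)--(G3)}.
\end{lemma}
Proof. Take $B$ from \eqref{eq:B} and rename $gx$ as $x$. Generically (G1) holds and $P_-x_0$, $P_-x_d$ are independent. The move after $B$ is then a proper level move. The extreme coefficients of $y^1$ are $P_+x_0$ and $P_-x_d$. Choose $g_1,g_2,\dots$ successively by Lemma \ref{le:generic}. This gives (G2).

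The vectors $w_j$ and $y^j_0$ are independent and lie in the plane $\xi_3=0$, while $y_1^j$ does not lie in it. So generically $h_j$ vanishes at none of $w_j$, $y_1^j\pm w_j$. Hence $\eta\ne0$ and $\eta\ne h_j(y_1^j)$. Therefore $z=(\eta,\zeta_j(y_0^j),0)$ is proportional to neither extreme coefficient of $y^{j+1}$, and $g_{j+1}z$ is generically regular.

For generic $h_j$ the line $\ker h_j\cap\ker h_j^*$ is spanned by a regular vector $e$. Fix $z'$ with $h_j(z')=\eta$ and $h_j^*(z')=0$. Then
$$g_j^{-1}z=z'+\frac{\zeta_j(y_0^j-z')}{\zeta_j(e)}\,e .$$
The fraction is a nonconstant function of $\zeta_j$, because $h_j^*(y_0^j-z')\ne0$. So $g_j^{-1}z$ is generically regular too. \hfill$\square$

\medskip
We shall need to deform chains. A junction applied to a curve $y$ before a level move is subject only to the equation $h(y_0)=0$. Before a lowering move the equations are $h(y_0)=h(y_1)=\zeta(y_0)=0$. If that move ends a reversed guard, then $y_0$, $y_1$ and the last coefficient of $y$ are independent. So these linear systems have locally constant rank. Consequently, in a chain of level moves and reversed guards with $\kappa=1$, a small change of the initial curve, or of a junction within its equations, extends to a small change of the rest of the chain. The guards remain guards: the equalities $B_{11}=B_{33}=0$ are automatic, and all other conditions are open.

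For curves of equal degree write $x\rs y$ if curves arbitrarily close to $y$ can be obtained from $x$ by level moves and invertible rational matrices. By the previous paragraph this relation is transitive.

\begin{lemma}\label{le:shear}
\textup{(a)} Let $x_0,x_d$ be independent, let $0\ne e\in V$, and let $h$ vanish at $e,x_0,\dots,x_{j-1}$. If $j=1$ or $e\notin\R x_0+\R x_d$, then
$$x\rs x'=x+\bigl(T^jh(x)+T^{-j}h^*(x)\bigr)e.$$

\textup{(b)} If $\xi_1x_0\ne0$, then $Dx\rs Dgx\rs Dx$ for a Zariski dense set of rational $g\in\SL_3$.
\end{lemma}
Proof. (a) We may assume $h\ne0$. Note that $e$ is not proportional to $x_0$, since it would then be proportional to $x_d$ as well. So for $j=1$ we can perturb $e$ and $h$ to get $e\notin\R x_0+\R x_d$. Now $h$ and $h^*$ are independent. Choose $\zeta=\zeta^*$ with $\zeta(e)=1$, $\zeta(x_0)\ne0$ and $\zeta(x_0')\ne0$, and put $g=(h,\zeta,h^*)$. Apply $j$ level moves to $gx$, add the first and third coordinates to the second, apply $\Omega$, and apply $j$ more level moves. The result is $\Omega gx'$.

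(b) The rational shears
$$x\mapsto x+(c\,\xi_1x+\bar c\,\xi_3x)e_2,\qquad x\mapsto x+\xi_2x\,(c,0,\bar c)\qquad(c\in K)$$
generate $\SL(V)$. Products of a fixed large number of them with small parameters are Zariski dense. So it suffices to prove $Dx\rs Dgx$ for one small shear $g$. For the first kind apply (a) to $Dx$ with $j=1$, $e=e_2$, $h=\bar c\,\xi_3$. For the second kind apply it twice with $j=1$: first with $e=(1,0,1)$, $h=\frac c2\xi_2$, and then with $e=(\sqrt2,0,-\sqrt2)$, $h=\frac c{2\sqrt2}\xi_2$. \hfill$\square$

\medskip
A \emph{coding} is a map $\iota:K\to V$, $\iota(u)=uy+\bar uy^*$, where $y$ and $y^*$ span a real plane containing none of the $e_i$. We write $\iota(T^{k/2})$ for the curve $T^{k/2}y+T^{-k/2}y^*$. A lattice $L\subset V$ \emph{fits} $\iota$ if $L\cap\iota(K)=\iota(\mathcal O)$. The next lemma provides the identities that divide an exponent by $k$.

\begin{lemma}\label{le:chain}
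For every odd $k\ge1$ there are codings $\iota_-,\iota_+$ and an admissible chain with first input $\iota_-(T^{k/2})$ and last output $\iota_+(T^{1/2})$. Its guards have $\kappa\le k$. Its moves can be given lattices, matched by the junctions, so that the first lattice fits $\iota_-$ and the last fits $\iota_+$. For $k=1$ the chain is a single level move.
\end{lemma}
Proof. For odd $d$ put
$$A^d=(T^{d/2},0,T^{-d/2}),\qquad W^d=(T^{d/2},\,T^{d/2-1}+T^{1-d/2},\,T^{-d/2}).$$
Lemma \ref{le:shear}(a), with $e=e_2$, $h=\mp\xi_3$ and $j=1,2$, gives
\begin{equation}\label{eq:reach}
W^{d+2}\rs A^{d+2}=DA^d\rs DW^d .
\end{equation}

Let $k\ge3$. By Lemma \ref{le:guard}, construct guards for $A^k$ (with $\kappa=k$) and for $W^k,W^{k-2},\dots,W^1$ (with $\kappa=1$). In each case take $g$ from the set in Lemma \ref{le:shear}(b). Generically $gA^k$ has the form $\iota_-(T^{k/2})$ for a coding $\iota_-$. Level moves can be reversed, so the last curve $y$ of the guard for a curve $x$ satisfies $Dx\rs y\rs Dx$.

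Begin with the guard for $A^k$. By \eqref{eq:reach}, level moves lead from its end arbitrarily close to the end of the guard for $W^k$. Run a small deformation of that guard backwards. Up to a constant matrix, we arrive close to $W^k$. In the same way we pass close to $W^{k-2}$, and so on, until we reach a curve of degree $1$. Append one more level move.

Now go through this chain from left to right. Whenever a junction precedes a level move and is not inside a guard, make it generic by a small change, and deform the rest of the chain. The curve to which it is applied is nondegenerate: it is the output either of a proper level move or of a reversed guard, and in the second case (G1) and (G2) apply. By Lemma \ref{le:generic} the junction becomes ordinary, the next move becomes proper, and (G4) holds for a preceding lowering move. The resulting chain is admissible. For $k=1$ we only apply a generic level move to $W^1$.

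The last move has input and output with leading coefficients $(0,\alpha,\beta)$ and $(\bar\beta,\alpha,0)$, where $\alpha\beta\ne0$. Both define codings, and their planes differ if $\alpha\ne\bar\alpha$. Let $G$ be the product of all junctions. Putting $T=1$ gives $G\iota_-(1)=\iota_+(1)$. Moreover $G\iota_-(K)\ne\iota_+(K)$ if the last move is chosen generically. Indeed, compare the image of $\iota_-(K)$ just before the last junction with the plane of the curve at that place. If they coincide, take $\alpha\ne\bar\alpha$. If not, vary the last junction outside the plane of the curve. So the vectors
$$\iota_-(1),\qquad\iota_-(\sqrt2),\qquad G^{-1}\iota_+(\sqrt2)$$
are independent. Give the first move the lattice they span, and transport it by the junctions. \hfill$\square$

\begin{lemma}\label{le:glue}
Let lattices $L,L'$ fit codings $\iota,\iota'$. There is an ordinary junction $g$ with $gL=L'$ and $g\iota=\iota'$ such that the columns of $g$ and $g^{-1}$ avoid finitely many given planes.
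\end{lemma}
Proof. Some $g_0$ satisfies the two equalities. Let $\rho:L\to\Z$ be onto with kernel $\iota(\mathcal O)$. All the matrices $g=g_0+y\otimes\rho$ with $y\in\iota'(\mathcal O)$ satisfy them too. Since $\rho(e_i)\ne0$, each column of $g$ ranges over a Zariski dense subset of an affine plane not containing $0$. The same holds for $g^{-1}=g_0^{-1}-g_0^{-1}y\otimes\rho g_0^{-1}$. Take $y$ generic. \hfill$\square$

\section{Constructing a graph of matrices that simulates the given machine}

\paragraph{\bf The graph.}
Let $\lambda$ be a large even power of $3+2\sqrt2$ such that $D(\lambda)$ preserves all the lattices of the chains for $k=1,3,5,7$. Such powers exist because $D(3+2\sqrt2)$ preserves a lattice in $V$. We build a finite graph $\G$ whose directed edges are labelled by matrices. An edge traversed backwards acts by the inverse of its label.

A move is represented by a \emph{circle}, that is, a directed cycle of even length with consecutively numbered vertices and all edges labelled $D(\lambda)$. A junction is represented by an edge between circles, called a \emph{bridge}. Unless stated otherwise a circle has length $2$ and its two bridges are attached at different vertices. From now on $\iota_\pm$ and $L$ refer to the chain for $k=1$, whose circle we call \emph{standard}.

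To each state we assign a \emph{row} of $R=3000$ standard circles joined consecutively. If the state is entered by tests for a prime $\ell$, the first circle has length $2\ell$. If it is left by such tests, the last circle has length $2\ell$. The first and last circles are joined to the rest of the row at their vertices $0$.

An instruction connects the last circle of its source to the first circle of its target. A test for $\ell$ gives a bridge from vertex $a$ to vertex $-a$ for every odd residue $a$ modulo $2\ell$ that passes the test. Any other instruction connects vertex $1$ to vertex $1$. Division by $\ell$ does so through a copy of the chain for $k=\ell$, multiplication through a copy of its reverse, and an idle instruction directly. All bridges outside the chains are labelled by Lemma \ref{le:glue}. They match the adjacent codings and lattices, and they satisfy (G4) where needed.

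Finally we attach six leaves by bridges labelled $I$:
\begin{itemize}
\item $o_1$ at vertex $1$ of the first circle of the initial state;
\item the \emph{halting leaf} at vertex $1$ of the last circle of the final state;
\item $o_2$ and three \emph{spare leaves} at the vertices $2,4,6,8$ of the first circle of $\sigma_0$, which has length $14$.
\end{itemize}
By determinism and reversibility, every vertex meets at most one bridge.

The vector $c_0=\iota_+(1)$ is regular, and a form $\rho_0$ with kernel $\iota_+(K)$ vanishes at no $e_i$. The halting leaf carries a loop labelled by a transvection $U=I+t\,c_0\otimes\rho_0\in\SL(L)$ with $|t|\ge\lambda$. Each spare leaf carries a loop $I+t\,c\otimes\rho\in\SL(L)$ with $|t|\ge\lambda$ and $(c,\rho)$ in a fixed small neighborhood of $(c_0,\rho_0)$. These three transvections will be chosen later, and no estimate depends on the choice.

\medskip
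\paragraph{\bf Safe vectors.}
We write $v\approx y$ if $v$ is a nonzero multiple of $y+O(\lambda^{-1})$. The constants in $O$, $\lesssim$ and $\asymp$ are independent of $\lambda$, the input and the path, and $\lambda$ is taken large compared with them. All paths are reduced, that is, without backtracking. A path entering a circle applies $D(\lambda^a)$ with an \emph{exponent} $a\ne0$ and then leaves. On a circle of length $2$ it leaves by the same bridge exactly when $a$ is even.

Let $y$ be the leading coefficient of $\iota_-$. Choose a regular vector $q$ with $L=\iota_-(\mathcal O)\oplus\Z q$ such that the form $\chi_0=\det(y,q,\cdot)$ vanishes at no $e_i$. A generic complement has these properties. Let $Z$ be the set of nonzero forms whose line makes an angle less than $\delta$ with $\R\chi_0$, where $\delta$ is a small constant.

A \emph{continuation} from a given place of a path is a form $\varphi\circ f$, where $\varphi\in Z$ and $f$ is the label of an extension of the path to $o_1$ or $o_2$. A vector $v$ at that place is \emph{safe} if $|\psi(v)|\asymp\|\psi\|\|v\|$ for all continuations $\psi$.

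In a pair we use the coordinates in which its nonlevel move is raising. Let all coordinates of $y$ be $\asymp\|y\|$, and let $a,b\ne0$. Direct multiplication, using $B_{11}=B_{33}=0$, gives
\begin{equation}\label{eq:pair}
D(\lambda^b)BD(\lambda^a)y\approx
\begin{cases}e_1,\ e_2\text{ or }e_3,&a\ne b,\\ P_+y/\|y\|,&a=b>0,\\ P_-y/\|y\|,&a=b<0.\end{cases}
\end{equation}
The norm is multiplied by $\asymp\lambda^{\gamma(a,b)}$, where $\gamma(a,b)=\max(|a|,|b|)$ if $ab>0$ and $\gamma(a,b)=|a|+|b|$ otherwise.

\begin{lemma}\label{le:safe}
The following vectors $v$ are safe:
\begin{itemize}
\item[(a)] $v\approx e_i$, leaving a circle by a nonspecial bridge;
\item[(b)] $v\approx y$ for a nonnegative unit vector $y$, leaving a level circle by a special bridge;
\item[(c)] $v\approx y$ for $y$ in a fixed finite set of regular vectors, entering a level circle by a nonspecial bridge.
\end{itemize}
\end{lemma}
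Proof. Enlarge (a) and (b) by allowing an angular error $\delta$. Enlarge (c) to the condition $|\xi_1v|,|\xi_3v|\ge\theta\|v\|$ for a small constant $\theta$. It suffices to prove that no continuation vanishes on the enlarged classes, because a form with no zero in the ball of radius $r\|v\|$ about $v$ satisfies $|\psi(v)|\ge r\|\psi\|\|v\|$. We use induction on the length of the extension.

A vector of class (c) leaves its circle $\approx e_1$ or $e_3$, so it passes to (a) or (b).

Consider class (a). At $o_1$ or $o_2$ no form in $Z$ vanishes at the vector. From another leaf it returns $\approx c$, in class (c). In a level circle it arrives in class (c). In a nonlevel circle it arrives close to $ge_i$, with comparable coordinates. If the exponent $a$ is even, it leaves in class (a). If $a$ is odd, apply \eqref{eq:pair}. For $a\ne b$ we get (a) or (b). For $a=b$ the exponent $b$ is odd, so the vector crosses $g_1$ and is in class (c) by (G4).

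A vector of class (b) is multiplied by $B^{-1}$, so its coordinates become comparable and of one sign. If $a$ is odd, it leaves in class (a). If $a$ is even, apply \eqref{eq:pair}. For $a\ne b$ we get (a) or (b). For $a=b$ the exponent $b$ is even, so the vector leaves by the special bridge. It is again in class (b), since $B_{12}B_{21}>0$ and $B_{23}B_{32}>0$. \hfill$\square$

\medskip
In particular $q$ is safe at $o_1$ and $o_2$. By the proof, its image is safe whenever it leaves a circle, except when it leaves a nonlevel circle by a special bridge. Let $\cL_i$ be the set of forms $\varphi\circ f$, where $\varphi\in Z$ and $f$ labels a nonempty path from $o_i$ to $o_1$ or $o_2$.

\medskip
\paragraph{\bf The main path.}
For an input $m$ put
$$p=\iota_-(\lambda^{m/2}),\qquad p'=\iota_-(\sqrt2\,\lambda^{m/2}).$$
Then $p,q,p'$ is a basis of $L$. The computation defines the \emph{main path} from $o_1$. In a row its exponent is the current code of the counters. In a chain its exponent is the smaller of the codes before and after the instruction. By construction, in a circle with exponent $\mu$ the image of $p$ passes from the input curve to the output curve of the move, both evaluated at $T=\lambda^\mu$. If $m$ is accepted, the main path carries $p$ to the halting leaf, into $\ker\rho_0$. Otherwise it reaches no further leaf. If the machine gets stuck, the path ends at a vertex without a bridge.

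\emph{For the rest of this section, $m$ is not accepted.} Let checkpoint $n\ge1$ be the place where the main path leaves its $n$th plain circle, and let $m_n$ be the exponent there. Checkpoint $0$ is $o_1$, and $m_0=m$. Let $p_n,q_n,p'_n$ be the images of $p,q,p'$ at checkpoint $n$, and put $r_n=\|p_n\|/\|q_n\|$.

Between checkpoints $n$ and $n+1$ there are at most one pair and one plain circle, with exponents at most $7m_n$. Up to constants, a plain circle, a raising pair and a lowering pair multiply the norm of $p$ by $1,T,T^{-1}$ respectively, and the norm of $q$ by $T,T,T^2$. Hence $r_{n+1}/r_n$ is $\asymp$ an integer power of $\lambda$, and
\begin{equation}\label{eq:growth}
r_{n+1}\le\lambda^{-m_{n+1}/2}r_n,\qquad\|q_{n+1}\|\ge\lambda^{m_{n+1}/2}\|q_n\|.
\end{equation}

For $\psi\in\cL_1$ put $u(\psi)=\psi(p)/\psi(q)$ and $\nu(\psi)=\psi(p')/\psi(q)$. The \emph{depth} of $\psi$ is the last checkpoint up to which its path agrees with the main path.

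\begin{lemma}\label{le:dev}
If $\psi$ has depth $n$, then $|u(\psi)|\asymp r_n\lambda^{-j}$ for an integer $j$ with $0\le j\le100m_n$.
\end{lemma}
Proof. Since $q_n$ is safe, $|u(\psi)|\lesssim r_n$. At any place where the images of $p$ and $q$ are both safe, $|u(\psi)|$ is $\asymp$ the ratio of their norms. We show that such a place is reached within a bounded number of circles after checkpoint $n$. Each step multiplies the ratio by $\asymp\lambda^{-i}$ for an integer $i$, which we call the loss. Following the main path through a pair loses at most $21m_n$. Let $\mu\le7m_n$ be the exponent of the main path in the circle or pair where the paths separate, and put $T=\lambda^\mu$.

\emph{Case 1: a plain circle, or the level circle of a lowering pair.} The image of $p$ enters with coordinates of relative sizes $T^{-1},1,1$. Table 1 shows the effect of an exponent $a\ne\mu$. The result is safe. The norm of $q$ is multiplied by $\asymp\lambda^{|a|}$, so the loss is at most $\mu$.
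$$\begin{array}{l|ccc}
&a<0&0<a<\mu&a>\mu\\\hline
\text{direction}&e_3&e_2&e_1\\
\text{growth of the norm}&\lambda^{-a}&1&\lambda^{a-\mu}
\end{array}$$
\begin{center}Table 1.\end{center}

\emph{Case 2: a raising pair.} The image of $p$ enters as $x(T)\approx x_0$. If the first exponent $a$ is even, it leaves $\approx e_1$ or $e_3$. Otherwise \eqref{eq:pair} applies to both $p$ and $q$, with no loss. The result is safe if $a\ne b$, and by (G2) also if $a=b<0$.

It remains to treat odd $a=b>0$ with $a\ne\mu$. Put $s=\lambda^a$ and $\varepsilon_j=\min(s,T)^{-\kappa}s^{j-1}$. Let a hat denote division of a curve by its highest power of the variable. Then
$$\hat x(T)-\hat x(s)=\varepsilon_1\bigl(\pm x_\kappa+O(\lambda^{-1})\bigr).$$
So for $j=1$ the vector about to cross $g_j$ is proportional to
\begin{equation}\label{eq:error}
\hat y^j(s)+\varepsilon_j\bigl(\pm w_j+O(\lambda^{-1})\bigr),\qquad\varepsilon_j\le\lambda^{-1}.
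\end{equation}
After a vector \eqref{eq:error} crosses $g_j$, its last two coordinates are nonzero constants up to $O(\lambda^{-1})$. Its first coordinate is
$$s^{-1}\bigl(h_j(y_1^j)+O(\lambda^{-1})\bigr)+\varepsilon_j\bigl(\pm h_j(w_j)+O(\lambda^{-1})\bigr).$$
Suppose $\varepsilon_j<s^{-1}$. Then any exponent other than $a$ gives a safe vector, as in Case 1. The exponent $a$, being odd, leads to $g_{j+1}$ and gives \eqref{eq:error} with $j+1$ in place of $j$. Since $\varepsilon_\kappa\ge s^{-1}$, this can continue only until some $j\le\kappa$ with $\varepsilon_j\ge s^{-1}$. There the first coordinate is $\varepsilon_j(\eta+O(\lambda^{-1}))$, with $\eta$ as in (G3). The vector leaves $\approx e_i$ or $\approx(\eta,\zeta_j(y_0^j),0)$, and it is safe by (G3) whichever bridge it takes. The total loss is at most $\log_\lambda\varepsilon_1^{-1}\le7\mu$.

\emph{Case 3: the nonlevel circle of a lowering pair.} Let the exponent be $a\ne0,\mu$. In the coordinates of the reverse chain, the image of $p$ becomes $D(\lambda^{\mu-a})x(T)$, where $x$ is the input of the guard. If $a$ is odd, it leaves by the ordinary bridge $\approx e_1$ or $e_3$, with loss at most $2\mu$. If $a$ is even, it continues as in Case 2 for the reverse chain, with the odd exponent $\mu-a\ne\mu$. The image of $q$ has exponent $-a$ instead. The function $\gamma$ is $1$-Lipschitz in its first argument, so this adds at most $2\mu$ to the loss in Case 2.

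In all cases the total loss is at most $100m_n$. \hfill$\square$

\begin{lemma}\label{le:gap}
There is a constant $C$, depending on $\lambda$ but not on $m$, with the following property. For $\psi,\psi'\in\cL_1$, the corresponding values $u,\nu$ and $u',\nu'$ satisfy
$$|u/u'|\notin[\lambda^{1/4},\lambda^{3/4}],\qquad|uu'|+|\nu-\nu'|\le C^m\max(|u|,|u'|).$$
\end{lemma}
Proof. Let the two depths be $n\le n'$, in either order. If $n'-n$ is at most twice the number of circles of $\G$, then $|u/u'|$ is $\asymp$ an integer power of $\lambda$ by Lemma \ref{le:dev}. Otherwise the main path passes through a whole row between these checkpoints, and the first such row has exponent at least $m_n/7$. By \eqref{eq:growth}, $r_{n'}\le\lambda^{-200m_n}r_n$. So one of $|u|,|u'|$ exceeds the other by a factor greater than $\lambda$. This proves the first assertion.

Put $S=\sum_i\lambda^{100m_i}/\|q_i\|$, summed over all checkpoints. For $i>R$ a whole row with exponent at least $m_i/7$ precedes checkpoint $i$. Hence $m_1+\dots+m_i\ge\max(400m_i,i)$. By \eqref{eq:growth} the $i$th term is $\lesssim\lambda^{-i/4}$, and so $S\lesssim\lambda^{100m}$.

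The directions of $p_i,q_i,e_3$ form a uniformly nondegenerate basis. For $i\ge1$ this follows from \eqref{eq:level} and $q_i\approx e_1$, and for $i=0$ from the regularity of $q$. Write
$$p_i'=a_iq_i+b_ip_i+d_ie_3.$$
The vectors $p_i,q_i,p_i'$ form a basis of one of finitely many lattices. Therefore $\|p_i\|\gtrsim1$ and $|d_i|\asymp(\|p_i\|\|q_i\|)^{-1}$. The label between checkpoints $i$ and $i+1$ has norm $\lesssim\lambda^{21m_i}$, so
$$|b_{i+1}-b_i|\lesssim\lambda^{21m_i}/\|q_i\|.$$
As $|b_0|\lesssim1$, we get $|b_n|\lesssim S$.

Both paths pass through checkpoint $n$, where $q_n$ is safe. Hence
$$\nu-\nu'=b_n(u-u')+O(|d_n|/\|q_n\|).$$
By Lemma \ref{le:dev}, $|d_n|/\|q_n\|\lesssim r_n/\|q_n\|\lesssim S\max(|u|,|u'|)$. Finally $|u|,|u'|\lesssim\|p\|\lesssim\lambda^{m/2}$. The second assertion follows. \hfill$\square$

\section{Main results}

We use four classical facts about $\SL_3(\Z)$. Here $E_{ij}(t)$ denotes an elementary matrix.
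\begin{itemize}
\item[(i)] For an integer $t\ne0$, the six matrices $E_{ij}(t)$ generate a subgroup of finite index \cite{Tits}.
\item[(ii)] Every subgroup of finite index contains a principal congruence subgroup \cite{BLS}.
\item[(iii)] The closure in the congruence topology of a finitely generated Zariski dense subgroup contains a principal congruence subgroup \cite{MVW}.
\item[(iv)] Every orbit of a subgroup of finite index on the real flag variety is dense \cite[Lemma 8.5]{Mos}.
\end{itemize}

\begin{theorem}\label{th:1}
There are a finitely generated free subgroup $\Phi\le\SL_3(\Z)$ and matrices $g_m\in\SL_3(\Z)$, computable from the input $m$, with the following property. If $m$ is accepted, then $\langle\Phi,g_m\rangle=\SL_3(\Z)$. Otherwise $\langle\Phi,g_m\rangle$ is the free product of $\Phi$ and the infinite cyclic group $\langle g_m\rangle$.
\end{theorem}
Proof. Identify $\SL(L)$ with $\SL_3(\Z)$. Labels of closed paths at $o_1$ lie in $\GL(L)=\SL(L)\times\{\pm I\}$, and we take their components in $\SL(L)$. Signs play no role below.

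\emph{Choice of the spare loops.} Let $F$ be the group given by the closed paths of $\G$ that avoid the spare leaves. Consider the identity component of its Zariski closure. It contains powers of the loops around two adjacent standard circles. These have no common invariant line or plane, because the bridge between them is ordinary. It also contains a transvection. The only connected irreducible subgroups of $\SL_3$ are $\SL_3$ and the conjugates of $\mathrm{SO}_3$, and the latter contain no transvections. So $F$ is Zariski dense.

By (iii), the closure of $F$ contains the principal congruence subgroup of some level $M$. Fix paths from $o_1$ to the spare leaves. By (iv), we can conjugate $E_{12}(1)$, $E_{23}(1)$, $E_{31}(1)$ by elements of that subgroup so that their flags, transported to the three leaves, are close to the flag of $(c_0,\rho_0)$. As spare loops take large powers of these conjugates, with exponents congruent to $1$ modulo $M$. The three elementary matrices generate $\SL_3(\Z)$. So the closed paths of $\G$ now give a dense subgroup in the congruence topology.

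\emph{Definition of $\Phi$ and $g_m$.} Let $\G^\vee$ be a copy of $\G$ that carries linear forms, with each label $g$ replaced by $\psi\mapsto\psi\circ g^{-1}$. Join $o_i^\vee$ to $o_i$ by an edge labelled by an isomorphism $J_i$ from the dual lattice of $L$ to $L$. Put $N=\lfloor\lambda^{1/2}\rfloor$ and
$$J_1=\begin{pmatrix}1&-Nt_1&0\\t_1&0&1\\0&-1&0\end{pmatrix},\qquad
J_2=\begin{pmatrix}2t_2^2&t_2&1\\t_2&1&0\\1&0&0\end{pmatrix}.$$
Here $J_1$ is written in the basis $p,q,p'$ and its dual, and $t_1=C_1^m$ for a large fixed integer $C_1$. The matrix $J_2$ is written in the basis $q,p,p'$ for the input $1$, and $t_2$ is a large fixed integer. Only $J_1$ depends on $m$.

Let $\Phi$ be the group given by the closed paths at $o_1$ that avoid the edge $J_1$. Let $g_m$ be given by a fixed closed path crossing that edge once. It is computable from $m$ and finitely many fixed data. The group $\Gamma=\langle\Phi,g_m\rangle$ is the image of the fundamental group of the whole graph.

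Let $Y$ be the set of vectors at which no form in $Z$ vanishes. We claim that for every $m$
\begin{equation}\label{eq:back}
J_i^{-1}Y\subset Z\qquad(i=1,2).
\end{equation}
Indeed,
$$J_1^{-1}=\begin{pmatrix}1&0&-Nt_1\\0&0&-1\\-t_1&1&Nt_1^2\end{pmatrix},\qquad
J_2^{-1}=\begin{pmatrix}0&0&1\\0&1&-t_2\\1&-t_2&-t_2^2\end{pmatrix}.$$
The third dual basis form $\chi$ vanishes at $p$ and $q$, so $\chi\approx\chi_0$. Hence $|\chi(y)|\asymp\|\chi\|\|y\|$ for $y\in Y$. The basis vectors and dual basis forms have norms at most exponential in $m$. So for large $C_1$ and $t_2$ the bottom right entry dominates, and $J_i^{-1}y$ is close in direction to $\chi$. This proves \eqref{eq:back}.

\emph{Suppose that $m$ is not accepted.} Let $Y_i$ be the set of vectors at which no form in $\cL_i$ vanishes. For $\psi,\psi'\in\cL_1$ we have
$$\frac{\psi'(J_1\psi)}{\psi(q)\psi'(q)}=t_1(u-Nu')+uu'+\nu-\nu'.$$
By Lemma \ref{le:gap}, $|u-Nu'|\ge\frac12\max(|u|,|u'|)$, and the right side is nonzero once $C_1>2C$. For $\psi,\psi'\in\cL_2$ the term $2t_2^2\psi(q)\psi'(q)$ dominates $\psi'(J_2\psi)$, since $q$ is safe. Thus $J_i\cL_i\subset Y_i$ for $i=1,2$.

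By definition, a nonempty path in $\G$ from $o_i$ to $o_j$ carries $Y_i$ into $Y$. A nonempty path in $\G^\vee$ from $o_j^\vee$ to $o_k^\vee$ carries $Z$ into $\cL_k$. So the successive pieces of a reduced path act as
$$Y_i\longrightarrow Y\xrightarrow{\ J_j^{-1}\ }Z\longrightarrow\cL_k\xrightarrow{\ J_k\ }Y_k .$$
A nonempty reduced closed path at $o_1$ that begins and ends in $\G$ therefore carries $q\in Y_1$ into $Y$. But $\pm q\notin Y$, because $\chi_0(q)=0$. Every nontrivial element of the fundamental group is conjugate to such a path. Hence this free group embeds in $\SL_3(\Z)$. This gives the free product. Since some input is not accepted, it also shows that $\Phi$ is free.

\emph{Suppose that $m$ is accepted.} Let $f$ be the label of the main path to the halting leaf. Put $c=f^{-1}c_0$ and $\omega=\rho_0\circ f$. Then $\omega(p)=0$. The two halting loops give elements of $\Gamma$ which, up to inversion, are
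$$\tau=I+t\,c\otimes\omega,\qquad\tau'=I+t\,J_1\omega\otimes\omega',\qquad\text{where }\omega'(y)=(J_1^{-1}y)(c).$$
From the matrix of $J_1$,
$$\omega(J_1\omega)=\omega(p)\bigl(\omega(p)+(1-N)t_1\omega(q)\bigr)=0.$$
Apply Lemma \ref{le:safe}(c) to $c_0$ and the reversed main path. It gives $c\in Y$. By \eqref{eq:back}, $J_1^{-1}c\in Z$, and so $\omega'(c)\ne0$. Also $\omega'(J_1\omega)=\omega(c)=0$.

Consequently $J_1\omega$ and $c$ are independent. In a rational basis beginning with multiples of them, $\tau=E_{23}(x)$ and $\tau'=E_{12}(x')E_{13}(x'')$ with $xx'\ne0$. These generate a Heisenberg group, which is a lattice in the upper unitriangular group. Since $\Gamma$ is Zariski dense, some element of $\Gamma$ takes the invariant flag of this group to an opposite flag. In a rational basis adapted to both flags, $\Gamma$ contains all $E_{ij}(t')$ for some integer $t'\ne0$. Rational conjugates of $\SL_3(\Z)$ are commensurable, so $\Gamma$ has finite index by (i). By (ii) it is closed in the congruence topology. It is also dense, and hence $\Gamma=\SL_3(\Z)$. \hfill$\square$

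\begin{theorem}\label{th:2}
There are a finitely generated free subgroup $\Phi\le\SL_3(\Z)$ and a matrix $\tau_0\in\SL_3(\Z)$ such that each of the following questions about a given $g\in\SL_3(\Z)$ is undecidable: whether the Zariski dense group $\langle\Phi,g\rangle$ equals $\SL_3(\Z)$, whether it contains $\tau_0$, whether it has finite index, whether it is free, and whether it is torsion-free.
\end{theorem}
Proof. Take $\Phi$ from Theorem \ref{th:1}. It contains a transvection. Let $\tau_0$ be an integer transvection with the same fixed plane and a different center. The two generate $\Z^2$, so no free group containing $\Phi$ contains $\tau_0$. Subgroups of finite index also contain $\Z^2$, and $\SL_3(\Z)$ has torsion. Thus for $g=g_m$ the answer to any one of the five questions determines whether $m$ is accepted. \hfill$\square$

\medskip
As in \cite{Rom}, the result passes to extensions with finitely generated kernel.

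\begin{proposition}
Suppose that a group $G$ maps onto $\GL_3(\Z)$ with finitely generated kernel. Then $G$ has a finitely generated subgroup $\widetilde\Phi$ for which the question ``$\langle\widetilde\Phi,g\rangle=G$?'' is undecidable.
\end{proposition}
Proof. Let $\widetilde\Phi$ be the preimage of $\Phi\times\{\pm I\}$. It is finitely generated. A preimage $g$ of $g_m$ can be found by enumerating words in the generators of $G$. By Theorem \ref{th:1}, $\langle\widetilde\Phi,g\rangle=G$ exactly when $m$ is accepted. \hfill$\square$

\medskip
This applies to the automorphism group of the free group of rank three and to that of every free nilpotent group of rank three.

\end{document}
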